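# Arbitrarily many mutually unbiased bases in dimensions $m p^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(d)$ be the maximum number of mutually unbiased bases in $\mathbb C^d$. We prove that $N(mp^n)\ge 2^{c\sqrt n}$ for every positive integer $m$ and every prime $p$, where $c=c(m,p)>0$. Thus every quantum system has arbitrarily many mutually unbiased bases once enough qubits, or enough qutrits, are adjoined to it. In particular, $N(d)$ is unbounded for $d\equiv2\pmod 4$, where only three bases were known, so the analogue of Euler's conjecture on Latin squares is false. Moreover, $N(d)$ is unbounded in every arithmetic progression, and tends to infinity along the integers composed of any finite set of primes.

## 1. Introduction

Two orthonormal bases of $\mathbb C^d$ are *unbiased* if $|\langle a,b\rangle|^2=1/d$ for all $a$ in the first and $b$ in the second. Let $N(d)$ be the largest number of mutually unbiased bases (MUBs) in $\mathbb C^d$.

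### Previous results

One has $N(d)\le d+1$, with equality for prime powers [10, 16]. Tensor products give [11]
$$N(de)\ge\min\{N(d),N(e)\}. \tag{1}$$
So $N(d)$ exceeds the smallest prime-power factor of $d$, and $N(d)\ge3$. A single small factor caps this bound, however large $d$ is. Constructions from nice error bases cannot do better [1]. Two kinds of improvement are known.

* Wocjan and Beth [15] used orthogonal Latin squares in square dimensions. They proved
$$N(s^2)\ge s^{1/14.8}\quad\text{for all large }s. \tag{2}$$
* Cárdenes Wuttig and Tindall [5] recently improved the tensor bound in many dimensions divisible by four. They proved $N(q(q+1))\ge q+1$ for prime powers $q\equiv3\pmod4$, as well as $N(12)\ge5$ and $N(3\cdot2^n)\ge6$ for $n\ge4$.

To my knowledge, four MUBs were not known in any dimension $d\equiv 2\pmod 4$. Nor was $N(mp^n)$ known to be unbounded in $n$ for any non-square $m$ prime to $p$.

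For upper bounds, Gribling and Polak [9] developed symmetry-reduced semidefinite programs aimed at Zauner's conjecture $N(6)=3$. They asked what is special about six, noting that orthogonal Latin squares of order six do not exist. Computer-assisted proofs of $N(6)=3$ have since appeared [6, 12].

For Latin squares, Euler conjectured that the obstruction at six persists for all orders $2$ modulo $4$. Bose, Shrikhande and Parker disproved this [3], and Chowla, Erdős and Straus showed that the number of orthogonal Latin squares tends to infinity. Klappenecker and Rötteler [11] asked whether likewise $N(d)\to\infty$.

### New results

**Theorem 1.** *For every positive integer $m$ and every prime $p$ there is $c>0$ such that*
$$N(mp^n)\ge 2^{c\sqrt n}\qquad\text{for all }n\ge1 .$$

So adjoining $O_m(\log^2k)$ qubits to an $m$-level system yields $k$ MUBs. By the bound $N(d)\le d+1$, order $\log k$ qubits are necessary.

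**Corollary 2.**

1. *$N(2\cdot3^n)\to\infty$. In particular, $N(d)$ is unbounded for $d\equiv2\pmod4$.*
2. *For every $k$ and every prime $p$ there is $e$ such that $N(d)\ge k$ for every multiple $d$ of $p^e$.*
3. *For every $k$, every infinite arithmetic progression contains an infinite subprogression on which $N(d)\ge k$.*
4. *For every finite set $S$ of primes there is $c>0$ such that $N(d)\ge \exp(c\sqrt{\log d})$ for all $d\ge 2$ whose prime factors lie in $S$.*

By part 3, no constant upper bound such as $N(6)=3$ extends to a congruence class. Part 4 answers the question of Klappenecker and Rötteler for dimensions with bounded prime factors. Their question for all $d$ is not settled here. The constants are very large, and the proof says nothing about small dimensions such as $10$.

### Outline

Section 2 constructs two Hadamard matrices of $p$-power order whose nonzero squared overlaps all equal $1/(mp^b)$. This is where the factor $m$ enters. Section 3 turns them into two unbiased bases of a special shape. Section 4 uses this pair $L$ times, always on the same $m$-level system, to produce $2^L$ bases that are unbiased apart from some identity factors. Section 5 removes those factors.

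Several ingredients adapt known ideas. Superposing vectors so that only one term of an inner product survives is the idea of [15]. The quadratic-character sequence in Lemma 3 is of the kind used by Björck [2] and Et-Taoui [7]. Lemma 6 follows Wilson's strategy of finding a design of large index and then reducing the index [14]. Its masking formula is a standard private-message protocol in the sense of [8]. The routing in Lemma 9 is inspired by the garden-hose model [4]. For further background see [13].

### Conventions

Fix a prime $p$. Powers of $p$ dividing $m$ can be absorbed into $p^n$, and the case $m=1$ is known. So in Sections 2–5 we assume $m>1$ and $p\nmid m$. A *$p$-power* is a number $p^e$ with $e\ge0$.

We identify an orthonormal basis with the unitary matrix having it as columns. A *Hadamard matrix* is a complex unitary matrix whose entries all have the same modulus. Thus $U$ and $U'$ are unbiased exactly when $U^*U'$ is Hadamard.

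Write $\delta_x$ for standard basis vectors and $\psi(t)=e^{2\pi \mathrm i t/p}$. For $G=\mathbb F_p^r$, the Fourier basis of $\mathbb C^G$ is $\chi_\eta(x)=|G|^{-1/2}\psi(\eta\cdot x)$. For a unimodular function $c$ on $G$, meaning $|c|\equiv1$, put
$$\hat c(\eta)=\frac1{|G|}\sum_x c(x)\psi(\eta\cdot x).$$
The numbers $|\hat c(\eta)|^2$ sum to $1$. We call $c$ *bent* if they are all equal. Bent functions exist on every $G$: take products of $\psi(x^2)$ for odd $p$, and of the function $(1,\mathrm i)$ for $p=2$. The function $\psi(xy)$ on $\mathbb F_p^2$ is bent for every $p$.

## 2. Creating the factor $m$

### Splitting numbers

Let $\mathcal R_0=\{p^j:j\in\mathbb Z\}$. Let $\mathcal R_{h+1}$ be the set of $x>0$ for which some unimodular $c$ on some $\mathbb F_p^r$ satisfies
$$x\,|\hat c(\eta)|^2\in\mathcal R_h\cup\{0\}\quad\text{for all }\eta .$$
Each $\mathcal R_h$ is invariant under multiplication by $p^{\pm1}$. Taking $c$ constant shows $\mathcal R_h\subseteq\mathcal R_{h+1}$. Put $\mathcal R=\bigcup_h\mathcal R_h$. If, for some $c$, all nonzero numbers $x|\hat c(\eta)|^2$ lie in $\mathcal R$, then $x\in\mathcal R$.

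**Lemma 3.** *Every positive element of $\mathbb Z[1/p]$ lies in $\mathcal R$.*

*Proof.* For $p=2$, the function $c=(1,e^{2\mathrm i\theta})$ has $|\hat c|^2=(\cos^2\theta,\sin^2\theta)$. Hence $\mathcal R$ is closed under addition, which proves the lemma in this case.

Let $p$ be odd, and let $\kappa$ be the quadratic character of $\mathbb F_{p^2}$, with $\kappa(0)=0$. Its Gauss sums have modulus $p$, and they are real because $\kappa(-1)=1$. On the additive group of this field, $c(x)=e^{\mathrm i\theta\kappa(x)}$ therefore satisfies
$$p^2\hat c(0)=1+(p^2-1)\cos\theta,\qquad p^2\hat c(\eta)=1-\cos\theta\pm\mathrm i\,p\sin\theta\quad(\eta\ne0).$$
So $|\hat c(0)|^2$ can be any number in $[0,1]$, while the other $p^2-1$ values of $|\hat c|^2$ are equal. It follows that
$$x\in\mathcal R\cup\{0\},\ \ y\in\mathcal R\quad\Longrightarrow\quad x+(p^2-1)y\in\mathcal R. \tag{3}$$

For an integer $a\ge0$, let $\Lambda_a$ be the set of positive elements of $a+(p^2-1)\mathbb Z[1/p]$. Each $\Lambda_a$ is dense in $(0,\infty)$. Since $ap^{-2j}\in\Lambda_a$ for $a\ge1$, it suffices to show that $\Lambda_a\subseteq\mathcal R$ for every $a$.

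Repeated use of (3) with $y\in\mathcal R_0$ shows that adding an element of $\Lambda_0$ to an element of $\mathcal R\cup\{0\}$ gives an element of $\mathcal R$. Thus $\Lambda_0\subseteq \mathcal R$. Also $\Lambda_1\subseteq\mathcal R$, because $x\in\Lambda_1$ implies $x-p^{-2j}\in\Lambda_0$ for large $j$.

We next show that every probability vector on $\mathbb F_p$ close enough to uniform equals $|\hat c|^2$ for some unimodular $c$. Take $c_\theta(x)=\psi(x^2)e^{\mathrm i\theta(x)}$, where $\theta(x)=\sum_t\theta_t\psi(tx)$ is real. We have $\hat c_0(\eta)=\gamma\,\psi(-\eta^2/4)$ with $|\gamma|^2=1/p$. The derivative of $\theta\mapsto\hat c_\theta(\eta)$ at zero is $\mathrm i\sum_t\theta_t\hat c_0(\eta+t)$. Using $\theta_{-t}=\overline{\theta_t}$, the derivative of $|\hat c_\theta(\eta)|^2$ is therefore
$$\frac{\mathrm i}{p}\sum_t\theta_t\,\bigl(\psi(-t^2/4)-\psi(t^2/4)\bigr)\,\psi(-\eta t/2).$$
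Since $p$ is odd, the bracket vanishes only for $t=0$. So the map $\theta\mapsto|\hat c_\theta|^2$ has derivative of rank $p-1$, and the claim follows from the inverse function theorem.

Now suppose $\Lambda_a\subseteq\mathcal R$, and let $x\in\Lambda_{a+1}$. Choose $x_1\in\Lambda_a$, $x_2\in\Lambda_1$ and $x_3,\dots,x_{p-1}\in\Lambda_0$, all very close to $x/p$. Then $x_p=x-x_1-\dots-x_{p-1}$ lies in $\Lambda_0$ and is close to $x/p$. Hence $(x_1,\dots,x_p)=x|\hat c|^2$ for some unimodular $c$, and $x\in\mathcal R$. ∎

### Splitting overlaps

A *pair* consists of two Hadamard matrices of the same order, that order being an even power of $p$. If their columns are $a_u$ and $b_v$, the *overlaps* of the pair are $\omega(u,v)=|\langle a_u,b_v\rangle|^2$. The next lemma lets us split all overlaps independently.

**Lemma 4.** *Given a pair, choose for every $(u,v)$ a unimodular function $c_{uv}$ on a space $G_{uv}=\mathbb F_p^{r(u,v)}$. Then there are an integer $J$ and a new pair whose nonzero overlaps all have the form*
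$$p^{-J}\,|G_{uv}|^4\,\omega(u,v)\,|\hat c_{uv}(\eta)|^2 .$$

*Proof.* For unimodular $c$ on $G$, consider these orthonormal bases of the *register* $\mathbb C^G\otimes\mathbb C^G$:
$$P(c)=\{c\chi_\eta\otimes\delta_y\}_{\eta,y},\qquad Q=\{\delta_y\otimes\chi_\eta\}_{\eta,y},\qquad E=\Bigl\{\sum_x\chi_\eta(x)\,\delta_x\otimes\delta_{x+y}\Bigr\}_{\eta,y}.$$
They are mutually unbiased, because the supports of vectors from different bases meet in exactly one point. A squared inner product between $P(1)$ and $P(c)$ is either $0$ or one of the numbers $|\hat c(\eta)|^2$.

For every $(u,v)$ take a register with group $G_{uv}$, and say that both $u$ and $v$ *own* it. Give each left index $u$ and each right index $v$ one further private register. Choose the private groups so that the product of the group orders owned by an index is the same $p$-power $g$ for all indices.

The first new basis consists of all vectors $a_u\otimes\bigotimes_e f_e$, where $e$ runs over the registers. Here $f_e$ ranges over $P(1)$ if $u$ owns $e$, and over $Q$ otherwise.

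The second consists of all vectors $b_v\otimes\bigotimes_e f_e$. Here $f_e$ ranges over $P(c_{uv})$ on each register $(u,v)$ owned by $v$, over $P(1)$ on the private register of $v$, and over $Q$ otherwise.

Both are orthonormal bases. Both are unbiased to the tensor product of the standard basis with the bases $E$. Written in that basis they form a pair.

Consider a vector of the first basis with index $u$ and one of the second with index $v$. In their squared inner product:

* the original space contributes $\omega(u,v)$;
* a register owned by neither index contributes $0$ or $1$;
* a register with group $G$ owned by exactly one contributes $|G|^{-2}$;
* the register $(u,v)$ contributes $0$ or some $|\hat c_{uv}(\eta)|^2$.

The factors of the third kind multiply to $(g/|G_{uv}|)^{-4}$. ∎

**Proposition 5.** *There is a pair whose nonzero overlaps all equal $1/w$, where $w=mp^b$ and $b\ge0$.*

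*Proof.* By Lemma 3, $m\in\mathcal R_h$ for some $h$. Start with the pair of order one, for which $m\omega=m$. If all nonzero values of $m\omega$ lie in $\mathcal R_{j+1}$, then Lemma 4 produces a pair for which they all lie in $\mathcal R_j$. After $h$ steps, every nonzero value has the form $m\omega(u,v)=p^{-e(u,v)}$.

For a large constant $e_0$, write each $e(u,v)+e_0$ as $3r+4s$ with integers $r,s\ge0$. Let $c_{uv}$ be a bent function on $\mathbb F_p^r$ times the constant function on $\mathbb F_p^s$. The nonzero values of $|G_{uv}|^4|\hat c_{uv}|^2$ then equal $p^{3r+4s}$. One more application of Lemma 4 makes all nonzero overlaps equal to $1/w$, where $w=mp^b$ and $b\in\mathbb Z$. The overlaps in a row sum to $1$, so $w$ is an integer and $b\ge0$. ∎

## 3. Two unbiased bases of a special shape

Fix the pair $(a_u),(b_v)$ of Proposition 5, and let $\nu$ be its order. Let $\Gamma$ be the bipartite graph joining $u$ to $v$ when $\langle a_u,b_v\rangle\ne0$. It is $w$-regular, and $0<w<\nu$ because $m\nmid\nu$.

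**Lemma 6.** *There are numbers $M$ and $D$, each equal to $m$ times a $p$-power, with the following property. In the disjoint union of $M$ copies of $\Gamma$, the vertices on each side can be coloured with $D$ colours so that every left colour is joined to every right colour by exactly one edge.*

*Proof.* **Step 1: equal numbers of edges.** For a colouring $f$ of the vertices of $\Gamma$ by $[m]=\{1,\dots,m\}$, let $A(f)$ be the $m\times m$ matrix counting edges by their left and right colours.

Choose a left vertex $u$, a neighbour $v$ and a right non-neighbour $v'$. Colour $u$ with $\alpha'$ and the other left vertices with $\alpha$. Colour one right vertex with $\beta'$ and the others with $\beta$. The matrices obtained when that vertex is $v$ and when it is $v'$ differ by
$$(\delta_\alpha-\delta_{\alpha'})(\delta_\beta-\delta_{\beta'})^{\mathsf T}.$$
Such matrices generate all integer matrices with zero row and column sums.

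The matrices of the $m$ constant colourings sum to $\nu wI$. This has the same row and column sums as the integer matrix with all entries $\nu w/m$. Hence there are integers $z_f$ with $\sum_f z_f=m$ such that $\sum_f z_fA(f)$ has equal entries. By symmetry, the sum of $A(f)$ over all $m^{2\nu}$ colourings also has equal entries.

For large $e$, write $p^e=t+m^{2\nu-1}s$ with $0\le t<m^{2\nu-1}$. Then all the numbers $tz_f+s$ are nonnegative. Take $tz_f+s$ copies of $\Gamma$ coloured by $f$, for each $f$, and call their union $\Gamma'$. It has $mp^e$ copies of $\Gamma$. Each left colour is joined to each right colour by
$$\lambda=mp^e\nu w/m^2=p^{e+b}\nu$$
edges.

**Step 2: reducing $\lambda$ to one.** For each left colour and right colour, label the edges between them bijectively by the field $\mathbb F_\lambda$. Call the labels $\ell(u,v)$, and set $\ell(u,v)=0$ on non-edges. Let $R$ be the set of right vertices of $\Gamma'$. Define $x_u=(\ell(u,v))_{v\in R}$ and $y_v=\delta_v$ in $\mathbb F_\lambda^R$, so that $x_u\cdot y_v=\ell(u,v)$.

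Take one copy of $\Gamma'$ for each $(r,r',s)\in\mathbb F_\lambda^R\times\mathbb F_\lambda^R\times\mathbb F_\lambda$. In this copy, give a left vertex $u$ of old colour $\alpha$, and a right vertex $v$ of old colour $\beta$, the new colours
$$(\alpha,\ x_u+r,\ x_u\cdot r'+s),\qquad(\beta,\ y_v+r',\ r\cdot(y_v+r')-s).$$

An edge joining $(\alpha,X,S)$ to $(\beta,Y,T)$ must have label $X\cdot Y-S-T$. This label and $(\alpha,\beta)$ determine an edge $(u,v)$ of $\Gamma'$. Then $X,Y,S$ determine $r,r',s$, and in that copy the last coordinate of the colour of $v$ is indeed $T$. So there is exactly one such edge. We obtain $M=mp^e\lambda^{2|R|+1}$ and $D=m\lambda^{|R|+1}$. ∎

Call a vector in $\mathbb C^M\otimes\mathbb C^Y$ a *graph vector* if it has the form
$$|Y|^{-1/2}\sum_{y\in Y}\varepsilon(y)\,\delta_{\kappa(y)}\otimes\delta_y$$
for some unimodular $\varepsilon$ and some map $\kappa:Y\to[M]$.

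**Proposition 7.** *There are an even power $q>1$ of $p$ and two unbiased bases $W_0,W_1$ of $\mathbb C^M\otimes\mathbb C^q$ that consist of graph vectors.*

*Proof.* Every colour class in Lemma 6 meets $D$ edges. It therefore has $h=D/w$ vertices, and $h$ is a $p$-power. Index each class by an $\mathbb F_p$-space $G$ of order $h$.

If the vertex with index $t$ in the left class $\gamma$ is the vertex $u$ of copy number $\kappa$, put $a_{\gamma,t}=\delta_\kappa\otimes a_u$. Define $b_{\gamma,t}$ likewise on the right. These are two orthonormal bases of $\mathbb C^M\otimes\mathbb C^\nu$. For each $\gamma,\gamma'$, exactly one of the inner products $\langle a_{\gamma,t},b_{\gamma',t'}\rangle$ is nonzero, and its modulus is $w^{-1/2}$.

In $\mathbb C^M\otimes\mathbb C^\nu\otimes\mathbb C^G\otimes\mathbb C^G$, let $W_0$ and $W_1$ consist respectively of the vectors
$$\sum_{t\in G}\chi_\eta(t)\,a_{\gamma,t}\otimes\delta_{t+z}\otimes\chi_\zeta,\qquad \sum_{t\in G}\chi_\eta(t)\,b_{\gamma,t}\otimes\chi_\zeta\otimes\delta_{t+z},$$
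where $\gamma$ is a colour and $\eta,z,\zeta\in G$. Both families are orthonormal bases. An inner product between them has exactly one nonzero term, of modulus $h^{-2}w^{-1/2}$. So they are unbiased.

Put $Y=[\nu]\times G\times G$ and $q=\nu h^2$. In any one of the displayed vectors, a point of $Y$ determines $t$, and hence the copy number $\kappa$. All entries of $a_u$ and $b_v$ have modulus $\nu^{-1/2}$, so the corresponding coefficient has modulus $q^{-1/2}$. ∎

## 4. From two bases to $2^L$ bases

Fix $L\ge1$. Our bases are indexed by strings $i\in\{0,1\}^L$. For $i\ne j$, let $r(i,j)$ be the first position at which they differ.

Let $K$ be the coordinate space over $\mathbb F_p$ of order $q$. Put $V=K^L\times K^L$, with coordinates $(y,z)$. Let $V_r$ be the subspace belonging to the coordinates $y_1,\dots,y_{r-1},z_1,\dots,z_r$. Its dimension over $\mathbb F_p$ is even.

**Proposition 8.** *There are unitaries $U_i$ on $\mathbb C^M\otimes\mathbb C^V$ such that, for $i\ne j$ and $r=r(i,j)$,*
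$$U_i^*U_j=I_{V_r}\otimes H_{ij}, \tag{4}$$
*where $I_{V_r}$ is the identity on $\mathbb C^{V_r}$ and $H_{ij}$ is a Hadamard matrix on the remaining tensor factors.*

*Proof.* Let $J_s$ be the $L\times L$ matrix over $\mathbb F_p$ whose $(t,u)$ entry is $1$ if $t+u=L+s+1$, and $0$ otherwise. Put $T_i=\sum_s i_sJ_s$.

The matrix $T_j-T_i$ vanishes outside the block $t,u>r$. Within that block it vanishes above the antidiagonal and equals $\pm1$ on the antidiagonal. So that block is invertible. (It is empty if $r=L$.)

Let $\Phi_i$ be multiplication by $\psi(z\cdot T_iy)$, and let $\mathcal F$ be the Fourier matrix on the $z$ coordinates. For $g\in\{0,1\}$, let $W_g^{(s)}$ be $W_g$ acting on $\mathbb C^M$ and the coordinate $y_s$. Define
$$\mathbf W_i=W^{(1)}_{i_1}W^{(2)}_{i_2}\cdots W^{(L)}_{i_L},\qquad U_i=\Phi_i\,\mathbf W_i\,\mathcal F .$$

Divide $U_i^*U_j$ into blocks according to the $z$ coordinates $\zeta,\zeta'$ of its row and column indices. Since $\mathbf W_i$ and $\mathbf W_j$ do not act on $z$, summing over $z$ shows that the $(\zeta,\zeta')$ block is $\mathbf W_i^*P\,\mathbf W_j$. Here $P$ is the coordinate projection onto
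$$\{y:(T_j-T_i)y=\zeta-\zeta'\}.$$
This set is empty unless $\zeta_s=\zeta'_s$ for all $s\le r$. In that case it is $\{y:y_{>r}=\eta\}$, where $\eta$ depends only on $\zeta_{>r}-\zeta'_{>r}$.

The factors $W_g^{(s)}$ with $s\le r$ commute with $P$, and those with $s<r$ cancel. The block is therefore the identity on $y_1,\dots,y_{r-1}$, tensored with
$$\mathbf V_i^*\,(H\otimes\delta_\eta\delta_\eta^*)\,\mathbf V_j. \tag{5}$$
Here $\mathbf V_i=W^{(r+1)}_{i_{r+1}}\cdots W^{(L)}_{i_L}$, and $H=W_{i_r}^*W_{j_r}$ is a Hadamard matrix on $\mathbb C^M$ and $y_r$.

Apply the factors of $\mathbf V_i$ one at a time to a standard basis vector. Each acts on a new $y$ coordinate, so Proposition 7 shows that the result is a graph vector in $\mathbb C^M\otimes\mathbb C^{K^{L-r}}$. Its component at $y_{>r}=\eta$ is a single vector $\delta_\kappa$, with coefficient of modulus $q^{-(L-r)/2}$. The same holds for $\mathbf V_j$.

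Hence every entry of (5) is an entry of $H$ times a number of modulus $q^{-(L-r)}$. This proves (4) with all entries of $H_{ij}$ of equal modulus. The matrix $H_{ij}$ is unitary because $U_i^*U_j$ is. ∎

## 5. Removing the identity factors

We want to replace $I_{V_r}$ in (4) by a Hadamard matrix without disturbing $H_{ij}$. The difficulty is that $r$ depends on both $i$ and $j$, whereas the change to basis $i$ may depend only on $i$. The following lemma resolves this.

Pair off the $\mathbb F_p$-coordinates of $V_r$. Choose a linear map $\Theta_r:V\to V$ such that $\xi\cdot\Theta_r\xi$ is the sum of the products of the paired coordinates of $\xi$. For $i\ne j$ and $r=r(i,j)$, set
$$\Theta_{ij}=\begin{cases}\Theta_r&\text{if }i_r=0,\\ 0&\text{if }i_r=1.\end{cases}$$
Let $F$ be the field of order $|V|^{3L+1}$, and let $Z=F^4$.

**Lemma 9.** *There are $\mathbb F_p$-linear maps $\mu_i:Z\to F^2$, $\sigma_i:V\to F^2$ and $\tau_i:Z\to V$ such that, for all $i\ne j$:*

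*(a) the map $(\mu_i,\mu_j):Z\to F^4$ is bijective;*

*(b) if $\mu_i\rho=\sigma_i\xi$ and $\mu_j\rho=\sigma_j\xi'$, then $\tau_i\rho=\Theta_{ij}\xi$.*

*Proof.* As an $\mathbb F_p$-space, identify $F$ with a direct sum of $3L+1$ copies of $V$. Call them *slots*, and name them in order
$$(1,0),(1,1),(1,*),\ \dots,\ (L,0),(L,1),(L,*),\ \mathrm{end}.$$
Let $S_i:V\to F$ be the inclusion into slot $(1,i_1)$. Define an $\mathbb F_p$-linear map $X_i:F\to F$ slot by slot:

* it moves slot $(s,i_s)$ to slot $(s,*)$;
* for $s<L$, it moves slot $(s,*)$ to slot $(s+1,i_{s+1})$;
* if $i_s=1$, it sends $\xi$ in slot $(s,0)$ to $\Theta_s\xi$ in the end slot;
* it annihilates every other slot.

Each $X_i$ maps every slot into later slots. Hence $X_iX_j$ is nilpotent.

Choose distinct elements $t_i\in F$, which is possible since $|F|\ge2^L$. For $\rho=(\rho_0,\rho_1,\rho_2,\rho_3)\in Z$, put
$$e_i=\rho_0+(\rho_1+\rho_2)t_i+\rho_3t_i^2,\qquad f_i=\rho_1+\rho_3t_i,\qquad g_i=-\rho_2-\rho_3t_i .$$
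Expanding gives
$$e_i-e_j=(t_i-t_j)(f_i-g_j)=(t_i-t_j)(f_j-g_i). \tag{6}$$
Define
$$\mu_i\rho=(e_i,\ f_i-X_ig_i),\qquad\sigma_i\xi=(0,\ S_i\xi),\qquad\tau_i\rho=\text{the end slot of }g_i .$$

Suppose $\mu_i\rho=\sigma_i\xi$ and $\mu_j\rho=\sigma_j\xi'$. Then $e_i=e_j=0$, so (6) gives $g_i=f_j$ and $g_j=f_i$. Thus
$$f_i=X_if_j+S_i\xi,\qquad f_j=X_jf_i+S_j\xi' . \tag{7}$$

If $\xi=\xi'=0$, nilpotency gives $f_i=f_j=0$, and so $\rho_1=\rho_3=0$. Then $g_i=0$ and $e_i=0$ give $\rho_2=\rho_0=0$. This proves (a).

In general, iterating (7) gives the finite sum
$$g_i=f_j=\sum_{a\ge0}X_j(X_iX_j)^aS_i\xi+\sum_{a\ge0}(X_jX_i)^aS_j\xi' .$$
Let $r=r(i,j)$. For $a<r$, the vector $(X_iX_j)^aS_i\xi$ is $\xi$ in slot $(a+1,i_{a+1})$. If $a+1<r$, then $X_j$ moves it to slot $(a+1,*)$. If $a+1=r$, then $X_j$ sends it to $\Theta_{ij}\xi$ in the end slot, and all later terms vanish.

By the same reasoning, the nonzero terms of the second sum lie in the slots $(s,j_s)$ with $s\le r$. So the end slot of $g_i$ is $\Theta_{ij}\xi$, which proves (b). ∎

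**Proposition 10.** *The space $\mathbb C^M\otimes\mathbb C^V\otimes\mathbb C^Z$ has $2^L$ mutually unbiased bases.*

*Proof.* By Lemma 9(a), $\mu_i$ is onto and its kernel has $|F|^2$ elements. Choose a set $\mathcal L_i$ of $|F|^2$ linear functionals $Z\to\mathbb F_p$ with distinct restrictions to this kernel. For $\xi\in V$, $b\in F^2$ and $\ell\in\mathcal L_i$, define a vector in $\mathbb C^Z$ by
$$\varphi^{i,\xi}_{b,\ell}(\rho)=\begin{cases}|F|^{-1}\,\psi\bigl(\ell(\rho)+\xi\cdot\tau_i\rho\bigr)&\text{if }\mu_i\rho=b+\sigma_i\xi,\\ 0&\text{otherwise.}\end{cases}$$
For fixed $i$ and $\xi$, these vectors are the columns of a unitary matrix $\Psi_{i,\xi}$. Indeed, different $b$ give disjoint supports, and for equal $b$ we can use orthogonality of characters.

Let $i\ne j$, and fix $b,\ell,b',\ell'$. By Lemma 9(a), the supports of $\varphi^{i,\xi}_{b,\ell}$ and $\varphi^{j,\xi'}_{b',\ell'}$ meet in a single point $\rho'+\rho''$. Here $\rho'$ depends only on $(b,b')$, and $\rho''$ is the solution of $\mu_i\rho''=\sigma_i\xi$, $\mu_j\rho''=\sigma_j\xi'$. It is linear in $(\xi,\xi')$. By Lemma 9(b), $\tau_i\rho''=\Theta_{ij}\xi$ and $\tau_j\rho''=\Theta_{ji}\xi'$. Therefore
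$$\bigl\langle\varphi^{i,\xi}_{b,\ell},\varphi^{j,\xi'}_{b',\ell'}\bigr\rangle=|F|^{-2}\,\psi\bigl(a_0+a\cdot\xi+a'\cdot\xi'-\xi\cdot\Theta_{ij}\xi+\xi'\cdot\Theta_{ji}\xi'\bigr), \tag{8}$$
where $a_0\in\mathbb F_p$ and $a,a'\in V$ do not depend on $\xi,\xi'$.

Let $\Pi_\xi=I_M\otimes\chi_\xi\chi_\xi^*$ be the Fourier projections on $\mathbb C^M\otimes\mathbb C^V$. Our bases are the unitaries
$$\widetilde U_i=(U_i\otimes I)\sum_{\xi\in V}\Pi_\xi\otimes\Psi_{i,\xi}.$$

Put
$$T_a=\sum_\xi\psi(a\cdot\xi)\,\Pi_\xi,\qquad C_{ij}=\sum_\xi\psi(\xi\cdot\Theta_{ij}\xi)\,\Pi_\xi .$$
By (8), the block of $\widetilde U_i^*\widetilde U_j$ with indices $(b,\ell),(b',\ell')$ is
$$\sum_{\xi,\xi'}\bigl\langle\varphi^{i,\xi}_{b,\ell},\varphi^{j,\xi'}_{b',\ell'}\bigr\rangle\,\Pi_\xi U_i^*U_j\Pi_{\xi'}=|F|^{-2}\psi(a_0)\;T_a\,C_{ij}^*\,U_i^*U_j\,C_{ji}\,T_{a'} .$$

The matrices $T_a$ and $T_{a'}$ act by translations of $V$, so they are permutation matrices. One of $C_{ij},C_{ji}$ is the identity. The other is a Hadamard matrix on $\mathbb C^{V_r}$ tensored with the identity, because $\psi(\xi\cdot\Theta_r\xi)$ is a bent function of the coordinates in $V_r$.

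By (4), $C_{ij}^*U_i^*U_jC_{ji}$ is thus a tensor product of two Hadamard matrices. So every entry of $\widetilde U_i^*\widetilde U_j$ has modulus $(M|V||Z|)^{-1/2}$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* The dimension in Proposition 10 is
$$M\,|V|^{1+4(3L+1)}=Mq^{2L(12L+5)}=mp^{n_L}.$$
Since $M$ and $q$ depend only on $m$ and $p$, there is $C=C(m,p)$ with $n_L+L\le CL^2$ for all $L\ge1$.

If $n\ge CL^2$, then $N(p^{n-n_L})>2^L$, and (1) gives $N(mp^n)\ge2^L$. For $n\ge C$, take $L=\lfloor\sqrt{n/C}\rfloor\ge\frac12\sqrt{n/C}$. For $n<C$, use $N(mp^n)\ge3$. The theorem follows with $c=1/(2\sqrt C)$. ∎

*Proof of Corollary 2.* Part 1 is the case $m=2$, $p=3$.

For part 2, write $d=p^nmm'$ with $p\nmid mm'$. Here $m$ is the product of the maximal prime-power factors of $d/p^n$ that are smaller than $k$. There are only finitely many possible $m$. So Theorem 1 gives $e=e(k,p)$ such that $N(mp^n)\ge k$ whenever $n\ge e$. Every maximal prime-power factor of $m'$ is at least $k$, and (1) gives $N(d)\ge k$.

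For part 3, choose a prime $p$ not dividing the common difference. The multiples of $p^e$ in the progression form an infinite subprogression, and part 2 applies.

For part 4, we may assume $d$ is large, since $N(d)\ge3$. Let $p^n$ be the largest prime-power factor of $d$. Then $n\ge c'\log d$ for some $c'=c'(S)>0$. Write $d/p^n=mt^2$ with $m$ squarefree, and put $a=\lfloor n/4\rfloor$. Then
$$d=(tp^a)^2\cdot mp^{\,n-2a}.$$
By (2), the first factor has at least $p^{a/14.8}$ MUBs. There are only finitely many possible pairs $(m,p)$, so by Theorem 1 the second factor has at least $2^{c''\sqrt n}$, where $c''=c''(S)>0$. Now apply (1). ∎

## References

1. M. Aschbacher, A. M. Childs, P. Wocjan, *The limitations of nice mutually unbiased bases*, J. Algebraic Combin. 25 (2007), 111–123.
2. G. Björck, *Functions of modulus 1 on $\mathbb Z_n$ whose Fourier transforms have constant modulus, and "cyclic $n$-roots"*, in Recent Advances in Fourier Analysis and Its Applications, 1990.
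3. R. C. Bose, S. S. Shrikhande, E. T. Parker, *Further results on the construction of mutually orthogonal Latin squares and the falsity of Euler's conjecture*, Canad. J. Math. 12 (1960), 189–203.
4. H. Buhrman, S. Fehr, C. Schaffner, F. Speelman, *The garden-hose model*, ITCS 2013.
5. M. Cárdenes Wuttig, J. Tindall, *More mutually unbiased bases*, arXiv:2609.40311.
6. M. Cárdenes Wuttig, J. Tindall, *Using topology to reveal all mutually unbiased bases in dimension six*, arXiv:2611.06917.
7. B. Et-Taoui, *Infinite family of equi-isoclinic planes in Euclidean odd dimensional spaces and of complex symmetric conference matrices of odd orders*, Linear Algebra Appl. 556 (2018).
8. U. Feige, J. Kilian, M. Naor, *A minimal model for secure computation*, STOC 1994.
9. S. Gribling, S. Polak, *Mutually unbiased bases: polynomial optimization and symmetry*, Quantum 8 (2024).
10. I. D. Ivanović, *Geometrical description of quantal state determination*, J. Phys. A 14 (1981), 3241–3245.
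11. A. Klappenecker, M. Rötteler, *Constructions of mutually unbiased bases*, arXiv:quant-ph/0309120.
12. OpenAI, *The maximum number of mutually unbiased bases in dimension six*, preprint, September 2026, github.com/openai/math.
13. D. McNulty, S. Weigert, *Mutually unbiased bases in composite dimensions – a review*, Quantum 10 (2026), 2051.
14. R. M. Wilson, *An existence theory for pairwise balanced designs, III*, J. Combin. Theory Ser. A 18 (1975), 71–79.
15. P. Wocjan, T. Beth, *New construction of mutually unbiased bases in square dimensions*, arXiv:quant-ph/0407081.
16. W. K. Wootters, B. D. Fields, *Optimal state-determination by mutually unbiased measurements*, Ann. Physics 191 (1989), 363–381.
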